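# The Levine–Weinberger conjecture for the first Dirichlet eigenvalue and estimates for moments of inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^n$ be a bounded open set, $n\ge3$. We prove that its Neumann and Dirichlet eigenvalues satisfy
$$\mu_{n+1}(\Omega)<\lambda_1(\Omega).$$
This settles the case $k=1$ of the Levine–Weinberger conjecture $\mu_{k+n}\le\lambda_k$ in all dimensions $n\ge 3$, with no assumption on the shape, topology or boundary of $\Omega$. In $\mathbb R^3$ the index is optimal, and the ball minimizes the number of Neumann eigenvalues below $\lambda_1$. For sets of given volume we use repeatedly folded trial functions when $\lambda_1$ is large, and affine functions when $\lambda_1$ is small. We do not prove the conjecture for general $k$.

*2020 Mathematics Subject Classification.* Primary 35P15; Secondary 35J05, 49R05.

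*Key words and phrases:* Neumann eigenvalue, Dirichlet eigenvalue, Levine–Weinberger conjecture.

## 1. Introduction

### 1.1. Friedlander's inequality and the Levine–Weinberger conjecture

Let $\Omega$ be a nonempty bounded open set in $\mathbb R^n$, $n\ge2$. Denote by
$$0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots,\qquad 0=\mu_1(\Omega)\le\mu_2(\Omega)\le\cdots$$
its Dirichlet and Neumann eigenvalues. As no regularity is assumed, the latter are understood as the min-max values
$$\mu_k(\Omega)=\inf_{\substack{E\subset H^1(\Omega)\\ \dim E=k}}\ \max_{0\ne v\in E}\frac{\int_\Omega|\nabla v|^2}{\int_\Omega v^2}.\tag{1.1}$$

In 1955, Payne [Pa55] proved that $\mu_{k+2}<\lambda_k$ for all $k$ on smooth convex planar domains. Levine and Weinberger [LW86] showed that every bounded convex domain in $\mathbb R^n$ satisfies
$$\mu_{k+n}(\Omega)\le\lambda_k(\Omega),\qquad\forall\,k\in\mathbb N.\tag{1.2}$$
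Both proofs use derivatives of a Dirichlet eigenfunction as trial functions, and depend on the sign of the boundary curvature. Without any curvature condition, Friedlander [Fr91] obtained $\mu_{k+1}\le\lambda_k$. Filonov [Fi05] then gave a short proof of the strict inequality under weaker regularity assumptions.

It is conjectured that (1.2) remains true without convexity. This is known as the Levine–Weinberger conjecture; see [BLP09] and [LMP23, Conjecture 3.2.42]. Rohleder [Ro25] proved it for simply connected planar Lipschitz domains, and recently showed that the inequality is strict there [Ro26].

In higher dimensions even the case $k=1$ has been open. The Faber–Krahn inequality and Kröger's upper bound [Kr92] together give this case when $n$ is large; see Filonov [Fi26] for inequalities in large dimensions. Filonov also deduced from the known isoperimetric inequalities that
$$\mu_3(\Omega)<\lambda_1(\Omega),\qquad n\ge3,\tag{1.3}$$
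see [Fi26] and the account in [Ro26]. To our knowledge, (1.3) is the best previous result for $\lambda_1$ on general domains in $\mathbb R^3$. This leaves the following problem.

**Question 1.1.** *Does every bounded domain in $\mathbb R^n$, $n\ge3$, have $n+1$ Neumann eigenvalues below its first Dirichlet eigenvalue?*

### 1.2. The conjecture for the first Dirichlet eigenvalue

Our main result answers Question 1.1 affirmatively.

**Theorem 1.2.** *Let $\Omega\subset\mathbb R^n$ be a bounded open set, $n\ge3$. Then*
$$\mu_{n+1}(\Omega)<\lambda_1(\Omega).$$
*Moreover, if $n\ge5$, then $\mu_{n+2}(\Omega)<\lambda_2(\Omega)$.*

The unit ball in $\mathbb R^3$ has $\mu_5=(3.342\ldots)^2>\pi^2=\lambda_1$. We therefore obtain a sharp statement in three dimensions.

**Corollary 1.3.** *Among bounded open sets $\Omega\subset\mathbb R^3$, the minimum of*
$$\#\{k:\ \mu_k(\Omega)<\lambda_1(\Omega)\}$$
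*equals $4$, and it is attained by balls.*

**Remark 1.4.** Theorem 1.2 is not the full conjecture. It makes no assertion about (1.2) for $k\ge3$, nor for $k=2$ when $n=3,4$. Our argument bounds the two spectra separately, so it is suited only to low eigenvalues.

### 1.3. Two estimates at fixed volume

Write $B$ for the unit ball of $\mathbb R^n$ and $\omega(n)$ for its volume. Theorem 1.2 rests on two estimates. The first involves only the Neumann spectrum.

**Theorem 1.5.** *Let $\Omega\subset\mathbb R^n$ be a bounded open set with $|\Omega|=\omega(n)$, $n\ge2$. For every integer $m\ge0$,*
$$\mu_{m+2}(\Omega)\le 2^{2m/n}\mu_2(B).$$

For $m=0$ this is the Szegő–Weinberger inequality [We56], and for $m=1$ it is the theorem of Bucur and Henrot [BH19]. For $m\ge2$ we use it only as a tool, and do not claim that it is sharp.

When $n=3,4$, the bound for $\mu_{n+1}(\Omega)$ in Theorem 1.5 exceeds $\lambda_1(B)$, so the Faber–Krahn inequality does not finish the proof. The second estimate handles the sets that are left over. Let $J_\nu$ be the Bessel function and $j_{\nu,s}$ its $s$-th positive zero.

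**Definition 1.6.** We call $\kappa$ *admissible* if $j_{n/2-1,1}<\kappa<j_{n/2,1}$. For such $\kappa$ we set
$$\Lambda_n(\kappa):=\left(n\,\kappa^{2n-1}\,\frac{J_{n/2}(\kappa)}{J_{n/2+1}(\kappa)}\right)^{1/n}.\tag{1.4}$$

**Theorem 1.7.** *Let $\Omega\subset\mathbb R^n$ be a bounded open set with $|\Omega|=\omega(n)$, $n\ge2$. Suppose that $\lambda_1(\Omega)<\Lambda_n(\kappa)$ for some admissible $\kappa$. Then for every unit vector $e$ and every $c\in\mathbb R$,*
$$\int_\Omega(x\cdot e-c)^2\,dx>\frac{|\Omega|}{\lambda_1(\Omega)}.\tag{1.5}$$
*In particular, $\mu_{n+1}(\Omega)<\lambda_1(\Omega)$.*

It matters that (1.5) holds in each direction separately. A lower bound for the polar moment of inertia would not make all affine functions usable in (1.1).

### 1.4. Method and plan of the paper

For Theorem 1.5 we compose Weinberger's trial functions [We56] with $m$ folds across hyperplanes. The use of a single fold goes back to Nadirashvili [Na02] and Girouard–Nadirashvili–Polterovich [GNP09]. Its Euclidean form is due to Bucur–Henrot [BH19]; see also Freitas–Laugesen [FL22]. To iterate it, we parametrize the folds by a tower of projective bundles, on which a count of zeros modulo two gives all the orthogonality conditions at once.

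For Theorem 1.7 we test $x\cdot e-c$ against $\partial_eu$, where $u$ is the first Dirichlet eigenfunction. This reduces (1.5) to a lower bound for $\int u$ in terms of $\int|\partial_eu|^2$. We obtain that bound from a volume-preserving stretch, symmetrization, and a nonlocal inequality on the ball. The quadratic form in this last inequality was studied by Brandolini, Freitas, Nitsch and Trombetti [BFNT11], and a closely related argument underlies the sharp Nash inequality of Carlen and Loss [CL93].

Section 2 contains the proof of Theorem 1.5, and Section 3 that of Theorem 1.7. In Section 4 we check that the two estimates together cover all sets, which gives Theorem 1.2. All functions are real-valued.

## 2. Neumann eigenvalues and repeated folding

This section is devoted to Theorem 1.5. Fix $m\ge1$, and choose $\rho>0$ such that $|x|\le\rho$ on $\Omega$. We regard $\mathbb R^n\subset\mathbb R^{n+1}\subset\cdots\subset\mathbb R^{n+m}$ in the usual way, with standard basis $e_1,\dots,e_{n+m}$.

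### 2.1. The parameter space

Let $M$ be the set of $m$-tuples $z=(\ell_1,\dots,\ell_m)$ of mutually orthogonal lines through the origin such that $\ell_i\subset\mathbb R^{n+i}$. Put $V_0=\mathbb R^n$ and
$$V_i(z):=\mathbb R^{n+i}\cap(\ell_1\oplus\cdots\oplus\ell_i)^\perp,\qquad V(z):=V_m(z).$$
Each $V_i(z)$ has dimension $n$. Once $\ell_1,\dots,\ell_{i-1}$ are chosen, $\ell_i$ is an arbitrary line in $V_{i-1}\oplus\mathbb Re_{n+i}$, and $V_i$ is its orthogonal complement in that space.

Thus $M$ is an iterated bundle with fibres $\mathbb{RP}^n$. It is a closed smooth manifold of dimension $nm$, and $V$ is a vector bundle of rank $n$ over it.

**Lemma 2.1.** *Any $m$ continuous sections of $V$ have a common zero.*

*Proof.* Consider a smooth vector bundle over a closed manifold whose rank equals the dimension of the base. The number of zeros of a smooth section transverse to the zero section is, modulo two, independent of the section; see [Hi76, Chapter 5]. A continuous section without zeros can be approximated by a smooth one without zeros. So it suffices to find a smooth section of $V^{\oplus m}$ with exactly one zero, this zero being nondegenerate.

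Let $\sigma_i(z)$ be the orthogonal projection of $e_{n+i}$ onto $V(z)$. Then $\sigma=(\sigma_1,\dots,\sigma_m)$ vanishes at $z$ if and only if
$$\ell_1\oplus\cdots\oplus\ell_m=\operatorname{span}\{e_{n+1},\dots,e_{n+m}\}.$$
Since $\ell_i\subset\mathbb R^{n+i}$ and the lines are orthogonal, this forces successively $\ell_i=\mathbb Re_{n+i}$ for $i=1,\dots,m$. Hence $\sigma$ has exactly one zero.

Near this zero, $\ell_i$ is spanned by a unique vector of the form
$$w_i=e_{n+i}+\xi_i+\sum_{l<i}a_{il}e_{n+l},\qquad \xi_i\in\mathbb R^n.$$
For $l<i$, the condition $w_i\perp w_l$ reads
$$a_{il}=-\xi_i\cdot\xi_l-\sum_{q<l}a_{iq}a_{lq}.$$
These equations determine the $a_{il}$ recursively as polynomials in $\xi=(\xi_1,\dots,\xi_m)$, with $a_{il}=O(|\xi|^2)$. So $\xi\in\mathbb R^{nm}$ is a local coordinate on $M$, and
$$\sigma_i=e_{n+i}-\sum_{l=1}^m\frac{e_{n+i}\cdot w_l}{|w_l|^2}\,w_l=-\xi_i+O(|\xi|^2).$$
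The zero is therefore nondegenerate. ∎

### 2.2. Folding maps

We now attach a map with $m$ folds to each point of $M$.

**Lemma 2.2.** *There is a continuous map*
$$M\times\{x\in\mathbb R^n:|x|\le\rho\}\ni(z,x)\longmapsto\Psi_z(x)\in\mathbb R^{n+m}$$
*with the following properties for each $z\in M$.*

*(i) $\Psi_z(x)\in V(z)$ and $|\Psi_z(x)|\le\rho$.*

*(ii) $\Psi_z$ is $1$-Lipschitz. Up to a null set, its domain is a disjoint union of at most $2^m$ open sets, on each of which $\Psi_z$ is the restriction of an affine isometry from $\mathbb R^n$ onto $V(z)$.*

*Proof.* Fix $i$. The line $\ell_i$ is spanned by $\cos\theta\,a+\sin\theta\,e_{n+i}$ for some unit vector $a\in V_{i-1}$ and a unique $\theta\in[0,\pi/2]$. For $y\in V_{i-1}$ with $|y|\le\rho$, write $y=y'+sa$ with $y'\perp a$, and define
$$\psi_i(y):=y'+\min\{s,\ 2\rho\sin\theta-s\}\,(\sin\theta\,a-\cos\theta\,e_{n+i}).\tag{2.1}$$
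This is the fold of $V_{i-1}$ across the hyperplane $\{s=\rho\sin\theta\}$, followed by a linear isometry onto $V_i$. Since $\rho\sin\theta\ge0$, we have $|\psi_i(y)|\le|y|$.

The vector $a$ is determined by $\ell_i$ except in two cases.

- If $\theta=0$, then $a$ is determined up to sign. Here $\psi_i(y)=y'+|s|e_{n+i}$, which does not depend on the sign.
- If $\theta=\pi/2$, then $a$ is arbitrary. Here $s\le\rho$ gives $\psi_i(y)=y$.

So $\psi_i(y)$ depends only on $(z,y)$. Formula (2.1) is continuous on the compact space of all compatible $(z,a,\theta,y)$, and the projection of that space onto the pairs $(z,y)$ is a quotient map. Hence $\psi_i(y)$ is continuous in $(z,y)$.

The composition $\Psi_z:=\psi_m\circ\cdots\circ\psi_1$ satisfies (i). It also satisfies (ii), because each fold is $1$-Lipschitz and at most doubles the number of pieces. ∎

### 2.3. The trial functions

Let us recall Weinberger's construction [We56]. Put $\mu=\mu_2(B)$. The corresponding eigenfunctions of $B$ are $g(|x|)x_l/|x|$, $1\le l\le n$, where $g(r)=r^{1-n/2}J_{n/2}(\sqrt\mu\,r)$. This function satisfies $g(0)=0$, $g'>0$ on $[0,1)$, $g'(1)=0$, and
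$$g''+\frac{n-1}rg'-\frac{n-1}{r^2}g+\mu g=0.$$
Extend $g$ by the constant $g(1)$ for $r\ge1$. Define
$$F(y):=g(|y|)\frac y{|y|},\quad F(0):=0,\qquad h(r):=g'(r)^2+\frac{n-1}{r^2}g(r)^2-\mu g(r)^2.$$
The map $F$ is Lipschitz on $\mathbb R^{n+m}$ and maps each linear subspace into itself. The function $h$ is continuous and decreases on $[1,\infty)$. On $(0,1)$, the equation for $g$ gives
$$h'=-\frac{2(n-1)}r\Big(g'-\frac gr\Big)^2-4\mu gg'\le0.$$
Summing the energy identities of the $n$ eigenfunctions, we conclude that
$$h\ \text{is nonincreasing},\qquad \int_Bh(|y|)\,dy=0.\tag{2.2}$$

The next lemma gives Weinberger's centre of mass. We find it by minimizing a convex energy, as in Laugesen [La21].

**Lemma 2.3.** *For each $z\in M$ there is a unique $c(z)\in V(z)$ such that*
$$\int_\Omega F(\Psi_z(x)-c(z))\,dx=0.\tag{2.3}$$
*Moreover, $c(z)$ is continuous in $z$.*

*Proof.* Let $G(r)=\int_0^rg$, which is convex and strictly increasing. The function
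$$V(z)\ni c\longmapsto\int_\Omega G(|\Psi_z(x)-c|)\,dx$$
is $C^1$ and tends to infinity with $|c|$. Its critical points are the solutions of (2.3).

If $c_0\neq c_1$ and $y$ is not on the line through them, then
$$\Big|y-\frac{c_0+c_1}2\Big|<\frac{|y-c_0|+|y-c_1|}2.$$
By Lemma 2.2 (ii), the preimage of a line under $\Psi_z$ is a null set. The function is therefore strictly convex, and has exactly one critical point.

If $|c|>\rho$, then $F(\Psi_z(x)-c)\cdot c<0$ for all $x\in\Omega$. Hence $|c(z)|\le\rho$. If $z_j\to z$, every limit point of $c(z_j)$ lies in $V(z)$ and solves (2.3), so it equals $c(z)$. ∎

*Proof of Theorem 1.5.* The case $m=0$ is [We56], so let $m\ge1$. By scaling, it suffices to prove $\mu_{m+2}(\Omega)\le\mu$ when $|\Omega|=2^m\omega(n)$.

**Step 1. Orthogonality.** Suppose that $\mu_{m+2}(\Omega)>\mu$. The spectral subspace of the Neumann Laplacian for $[0,\mu]$ then has dimension at most $m+1$, and it contains the constants. It is thus spanned by $1,f_1,\dots,f_m$, where some $f_i$ may be zero. Every nonzero $w\in H^1(\Omega)$ orthogonal to these functions satisfies
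$$\int_\Omega|\nabla w|^2>\mu\int_\Omega w^2.\tag{2.4}$$

By Lemmas 2.2 and 2.3, the maps
$$z\longmapsto\int_\Omega F(\Psi_z(x)-c(z))f_i(x)\,dx,\qquad 1\le i\le m,$$
are continuous sections of $V$. Lemma 2.1 provides a common zero $z$.

Identify $V(z)$ with $\mathbb R^n$ by an orthonormal basis, and let $v_1,\dots,v_n$ be the components of $F(\Psi_z-c(z))$. They are Lipschitz, they do not all vanish, and each is orthogonal to $1,f_1,\dots,f_m$. So (2.4) yields
$$I:=\sum_{l=1}^n\int_\Omega\big(|\nabla v_l|^2-\mu v_l^2\big)>0.\tag{2.5}$$

**Step 2. The energy.** By Lemma 2.2 (ii), the image of Lebesgue measure on $\Omega$ under $\Psi_z-c(z)$ has a density $\varrho$ with
$$0\le\varrho\le2^m,\qquad\int_{\mathbb R^n}\varrho=2^m\omega(n).$$
As $\Psi_z$ is a local isometry almost everywhere, we have $I=\int h(|y|)\varrho(y)\,dy$. From (2.2) it follows that
$$I=\int_{\mathbb R^n}\big(h(|y|)-h(1)\big)\big(\varrho(y)-2^m\mathbf 1_B(y)\big)\,dy\le0,$$
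because the two factors have opposite signs both inside and outside $B$. This contradicts (2.5). ∎

## 3. Moments of inertia and the first Dirichlet eigenvalue

We turn to Theorem 1.7. Put $\nu=n/2-1$, fix an admissible $\kappa$, and set
$$\alpha:=-\kappa^2\frac{J_\nu(\kappa)}{J_{\nu+2}(\kappa)}.$$
By the interlacing of Bessel zeros, $j_{\nu,1}<\kappa<j_{\nu,2}$. Thus $J_\nu(\kappa)<0$, while $J_{\nu+1}(\kappa)$ and $J_{\nu+2}(\kappa)$ are positive. The recurrence $J_\nu(\kappa)+J_{\nu+2}(\kappa)=\frac n\kappa J_{\nu+1}(\kappa)$ then shows that
$$0<\alpha<\kappa^2,\qquad(\kappa^2-\alpha)\,\kappa^{2(n-1)}=\Lambda_n(\kappa)^n.\tag{3.1}$$

### 3.1. A nonlocal inequality

We begin with radial functions on the ball; compare [BFNT11].

**Lemma 3.1.** *Every radial $w\in H_0^1(B)$ satisfies*
$$\int_B|\nabla w|^2+\frac\alpha{\omega(n)}\Big(\int_Bw\Big)^2\ge\kappa^2\int_Bw^2.$$

*Proof.* Let $q(v,w)=\int_B(\nabla v\cdot\nabla w-\kappa^2vw)$. The radial Dirichlet eigenvalues of $B$ are the numbers $j_{\nu,s}^2$, and exactly one of them lies below $\kappa^2$. So $q$ cannot be negative definite on a two-dimensional space of radial functions in $H_0^1(B)$.

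Consider $\phi(x)=|x|^{-\nu}J_\nu(\kappa|x|)-J_\nu(\kappa)$, which belongs to $H_0^1(B)$. It satisfies $-\Delta\phi-\kappa^2\phi=\kappa^2J_\nu(\kappa)$ and
$$\int_B\phi=\omega(n)\Big(\frac n\kappa J_{\nu+1}(\kappa)-J_\nu(\kappa)\Big)=\omega(n)J_{\nu+2}(\kappa)>0.$$
Hence for every $w\in H_0^1(B)$,
$$q(\phi,w)=\kappa^2J_\nu(\kappa)\int_Bw=-\frac\alpha{\omega(n)}\int_B\phi\int_Bw.\tag{3.2}$$
In particular, $q(\phi,\phi)<0$.

Given a radial $w$, write $w=s\phi+w_0$ with $\int_Bw_0=0$. By (3.2), $q(\phi,w_0)=0$. It follows that $q(w_0,w_0)\ge0$, since otherwise $q$ would be negative definite on the span of $\phi$ and $w_0$. Therefore
$$q(w,w)\ge s^2q(\phi,\phi)=-\frac\alpha{\omega(n)}\Big(\int_Bw\Big)^2.\qquad∎$$

A stretch now lets us single out one direction on an arbitrary set.

**Lemma 3.2.** *Let $\Omega$ be a bounded open set with $|\Omega|=\omega(n)$. For every unit vector $e$ and every nonnegative $u\in H_0^1(\Omega)$,*
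$$\frac1{\Lambda_n(\kappa)}\Big(\kappa^2\int_\Omega|\nabla u|^2-\alpha\int_\Omega|\partial_eu|^2\Big)+\frac\alpha{|\Omega|}\Big(\int_\Omega u\Big)^2\ge\kappa^2\int_\Omega u^2.\tag{3.3}$$

*Proof.* Put
$$a=\frac{\kappa^2-\alpha}{\Lambda_n(\kappa)},\qquad b=\frac{\kappa^2}{\Lambda_n(\kappa)}.$$
Let $A$ be the linear map equal to $\sqrt a$ times the identity on $\mathbb Re$, and to $\sqrt b$ times the identity on $e^\perp$. By (3.1), $\det A=1$.

The function $u\circ A$ belongs to $H_0^1(A^{-1}\Omega)$, and $|A^{-1}\Omega|=\omega(n)$. Its symmetric decreasing rearrangement $w$ therefore belongs to $H_0^1(B)$, and has the same $L^1$ and $L^2$ norms as $u$. The Pólya–Szegő inequality gives
$$\int_B|\nabla w|^2\le\int_{A^{-1}\Omega}|\nabla(u\circ A)|^2=b\int_\Omega|\nabla u|^2-(b-a)\int_\Omega|\partial_eu|^2.$$
Applying Lemma 3.1 to $w$ proves (3.3). ∎

### 3.2. Affine trial functions

*Proof of Theorem 1.7.* Write $\lambda=\lambda_1(\Omega)$, and let $u\ge0$ be a first Dirichlet eigenfunction with $\int_\Omega u^2=1$. Fix a unit vector $e$, and set
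$$t:=\frac1\lambda\int_\Omega|\partial_eu|^2\in(0,1],\qquad S:=\frac1{|\Omega|}\Big(\int_\Omega u\Big)^2.$$
Lemma 3.2 reads
$$\frac\lambda{\Lambda_n(\kappa)}(\kappa^2-\alpha t)+\alpha S\ge\kappa^2.$$
By (3.1), $\kappa^2-\alpha t>0$. As $\lambda<\Lambda_n(\kappa)$, we find $\kappa^2-\alpha t+\alpha S>\kappa^2$, that is,
$$S>t.\tag{3.4}$$

Since $u\in H_0^1(\Omega)$, for every $c\in\mathbb R$ we have
$$\int_\Omega u=-\int_\Omega(x\cdot e-c)\,\partial_eu.$$
The Cauchy–Schwarz inequality then gives
$$S|\Omega|\le t\lambda\int_\Omega(x\cdot e-c)^2\,dx,$$
and (1.5) follows from (3.4).

By (1.5), every nonconstant affine function has Rayleigh quotient strictly less than $\lambda$. Nonzero constants have quotient zero. The affine functions form a subspace of $H^1(\Omega)$ of dimension $n+1$, on which the maximum in (1.1) is attained. Hence $\mu_{n+1}(\Omega)<\lambda$. ∎

## 4. The Neumann–Dirichlet inequality

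It remains to compare the constants in Theorems 1.5 and 1.7. We need an explicit bound for $\mu_2(B)$.

**Lemma 4.1.** *For $n\ge2$,*
$$\mu_2(B)\le P_n:=\frac{(n+2)(n+5)(n+6)}{n^2+12n+38}.$$

*Proof.* The function $v=x_1(1-|x|^2/3)$ has mean zero in $B$ and zero normal derivative on $\partial B$. It satisfies $-\Delta v=\frac23(n+2)x_1$. Using $\int_Bx_1^2|x|^{2s}=\omega(n)/(n+2+2s)$, we compute
$$\int_B|\nabla v|^2=\frac{4(n+5)\,\omega(n)}{9(n+4)},\qquad\int_Bv^2=\frac{4(n^2+12n+38)\,\omega(n)}{9(n+2)(n+4)(n+6)}.$$
The quotient of these two numbers is $P_n$. ∎

Theorem 1.2 is invariant under dilations, so from now on we assume $|\Omega|=\omega(n)$. Theorem 1.5 with $m=n-1$ and Lemma 4.1 give
$$\mu_{n+1}(\Omega)\le K_n:=4^{1-1/n}P_n.\tag{4.1}$$

### 4.1. Dimensions three and four

*Proof of Theorem 1.2 for $n=3,4$.* It suffices to find an admissible $\kappa$ such that
$$K_n<\Lambda_n(\kappa).\tag{4.2}$$
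Indeed, if $\lambda_1(\Omega)\ge\Lambda_n(\kappa)$, then (4.1) and (4.2) give $\mu_{n+1}(\Omega)<\lambda_1(\Omega)$. If $\lambda_1(\Omega)<\Lambda_n(\kappa)$, then Theorem 1.7 gives the same conclusion.

**Step 1. The case $n=3$.** Here $P_3=360/83<4.34$, so
$$K_3^3=16P_3^3<1308.$$
Take $\kappa=5\pi/4$. It is admissible, since $j_{1/2,1}=\pi$ and $j_{3/2,1}=4.493\ldots$. Because $\sin\kappa=\cos\kappa$, the elementary formulas for Bessel functions of half-integer order give
$$\frac{J_{3/2}(\kappa)}{J_{5/2}(\kappa)}=\frac{\kappa(\sin\kappa-\kappa\cos\kappa)}{(3-\kappa^2)\sin\kappa-3\kappa\cos\kappa}=\frac{\kappa(\kappa-1)}{\kappa^2+3\kappa-3}.$$
From $3.926<\kappa<3.927$ we get $\kappa^6>3661$ and $\kappa^2+3\kappa-3<24.21$. Therefore
$$\Lambda_3(\kappa)^3=\frac{3\kappa^6(\kappa-1)}{\kappa^2+3\kappa-3}>\frac{3\cdot3661\cdot2.926}{24.21}>1327,$$
which proves (4.2).

**Step 2. The case $n=4$.** Here $P_4=90/17<5.3$, so
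$$K_4^4=64P_4^4<50500.$$
Take $\kappa=4$. It is admissible, since $j_{1,1}=3.831\ldots$ and $j_{2,1}=5.135\ldots$. The power series of $J_2(4)$ and $J_3(4)$ alternate, and their terms decrease in absolute value from the second term on. Hence
$$J_2(4)>4\Big(\frac12-\frac23+\frac13-\frac4{45}+\frac2{135}-\frac8{4725}\Big)>0.36,$$
$$J_3(4)<8\Big(\frac16-\frac16+\frac1{15}-\frac2{135}+\frac2{945}\Big)<0.44.$$
It follows that
$$\Lambda_4(4)^4=4^8\,\frac{J_2(4)}{J_3(4)}>65536\cdot\frac9{11}>53600,$$
and (4.2) holds again. ∎

### 4.2. Five and higher dimensions

*Proof of Theorem 1.2 for $n\ge5$.* We show that
$$K_n<4n<\lambda_1(B).\tag{4.3}$$

For the first inequality, note that
$$\Big(n+\frac43\Big)(n^2+12n+38)-(n+2)(n+5)(n+6)=\frac{n^2+6n-28}3>0,$$
so $P_n<n+4/3$. Also $4^{1/n}>1+(\log4)/n>1+4/(3n)$. Together these give $K_n<4n$.

For the second, recall that $\lambda_1(B)=j_{\nu,1}^2$ with $\nu=n/2-1$. If $n=5$, then $j_{3/2,1}^2>4.49^2>20$. If $n\ge6$, we use Rayleigh's formula [Wa44, §15.51],
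$$\sum_{s\ge1}j_{\nu,s}^{-4}=\frac1{16(\nu+1)^2(\nu+2)}.$$
It implies $j_{\nu,1}^2>n\sqrt{2n+4}\ge4n$, and (4.3) follows.

Now (4.1), (4.3) and the Faber–Krahn inequality yield
$$\mu_{n+1}(\Omega)\le K_n<\lambda_1(B)\le\lambda_1(\Omega).$$
Finally, the Krahn–Szegő inequality states that $\lambda_2(\Omega)\ge2^{2/n}\lambda_1(B)$; see [He06]. Applying Theorem 1.5 with $m=n$, we conclude that
$$\mu_{n+2}(\Omega)\le4P_n=2^{2/n}K_n<2^{2/n}\lambda_1(B)\le\lambda_2(\Omega).\qquad∎$$
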